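\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{parskip}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmpl}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\LK}{\Lambda_{\mathrm{K3}}}
\newcommand{\ptop}{\pi_1^{\mathrm{top}}}
\newcommand{\mc}[1]{\mathcal{#1}}
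\newcommand{\ol}[1]{\overline{#1}}

\begin{document}

\title[The fundamental group of the moduli of K3 surfaces]{The \'etale fundamental group of the moduli space of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all but finitely many $d$ we compute the \'etale fundamental group of the moduli stack of polarized complex K3 surfaces of degree $2d$. It is the profinite completion of the monodromy group, so every connected finite \'etale cover is dominated by a spin level structure. The analogous statement holds for hyperk\"ahler manifolds with $b_2\geq 18$. For each component of the discriminant we place two Hilbert modular surfaces in the moduli space, and we use their congruence subgroup property, together with a thin subgroup of $\SL_2(\ZZ)$, to show that no finite cover ramifies along that component. As an application we find how far a section of the fundamental exact sequence is determined by its Galois representation. No conjectures are assumed.
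\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is a problem of Klevdal \cite[\S 1.1]{Kle}, which arose from the section conjecture for moduli spaces. A geometrically connected variety or Deligne--Mumford stack $X$ over a number field $K$ has an exact sequence of \'etale fundamental groups
\begin{equation}\label{fundseq}
1 \to \pi_1(\ol{X}) \to \pi_1(X) \to G_K \to 1 .
\end{equation}
Each rational point splits it, and the section conjecture for $X$ asks whether rational points correspond bijectively to $\pi_1(\ol X)$-conjugacy classes of sections. Patrikis, Voloch and Zarhin \cite{PVZ} studied this for the moduli space $\mc{A}_g$ of principally polarized abelian varieties, $g\geq 2$. Their method depends on the isomorphism $\pi_1(\ol{\mc{A}_g})\cong \mathrm{Sp}_{2g}(\hat\ZZ)$, which turns sections into Galois representations. Motivic conjectures are then used to recognize these representations.

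Klevdal and Baldi \cite{Kle,Baldi} proved conditional recognition theorems for K3 surfaces. The computation of the fundamental group remained open. Let $\mc F_{2d}$ be the moduli stack of K3 surfaces with a primitive ample class of degree $2d$. Fix a primitive vector $h$ of square $2d$ in $\LK=U^{\oplus 3}\oplus E_8(-1)^{\oplus 2}$, put $\Lambda_{2d}=h^\perp$, and let $\Gamma_{2d}$ be the stabilizer of $h$ in $\Or^+(\LK)$. Then $\mc F_{2d}(\CC)$ is the quotient by $\Gamma_{2d}$ of a period domain from which infinitely many hyperplane sections have been removed. Loops around these generate the kernel of the monodromy representation
\[ \ptop(\mc F_{2d}(\CC)) \to \Gamma_{2d}, \]
and this kernel is not finitely generated. Klevdal suggested that it might nevertheless die in the profinite completion, and asked whether sections can be recovered from the representations attached to them. On the geometric fundamental group the representation in question is
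\[ \alpha\colon \pi_1(\ol{\mc F_{2d}}) \to \Or(\Lambda_{2d}\otimes\hat\ZZ). \]
We prove that the kernel does die, in all but finitely many degrees. Write $\mc K_{2d}$ for the stabilizer of $h$ in $\Spin(\LK)(\hat\ZZ)$.

\begin{thm}\label{main}
There is an effectively computable integer $d_0$ such that, for every $d\geq d_0$, monodromy induces an isomorphism
\[ \pi_1(\ol{\mc F_{2d}}) \xrightarrow{\ \sim\ } \widehat{\Gamma}_{2d}\cong \big(\mc K_{2d}/\{\pm1\}\big)\rtimes \ZZ/2 . \]
The kernel of $\alpha$ is the group $Z=\big(\prod_p\{\pm 1\}\big)/\{\pm1\}$.
\end{thm}

Thus $\mc F_{2d}$ has the congruence subgroup property: every connected finite \'etale cover of $\ol{\mc F_{2d}}$ is dominated by the cover attached to a congruence subgroup of the spin group. Some restriction on $d$ is needed, since the theorem is false for $d=1$ (example \ref{sextics}). We deduce theorem \ref{main} from a statement about hyperplane arrangements. Its notation is explained in sections \ref{lattices} and \ref{K3}; in particular $q(u)=(u,u)/2$, and $D_\Delta$ is the period domain with the hyperplanes orthogonal to $\Delta$ removed.

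\begin{thm}\label{general}
Let $\Lambda$ be an even lattice of signature $(3,n)$ with $n\geq 15$, and let $B$ be a positive integer. There is a constant $d_0=d_0(\Lambda,B)$ with the following property. Suppose that
\begin{enumerate}
\item $h\in\Lambda$ is primitive with $q(h)\geq d_0$, and $M=h^\perp$;
\item $\Gamma$ is a subgroup of finite index in $\Or^+(M)$;
\item $\Delta$ is a $\Gamma$-stable set of vectors $u\in M$ with $-B\leq q(u)<0$.
\end{enumerate}
Then $\ptop([D_\Delta/\Gamma])\to\Gamma$ induces an isomorphism of profinite completions.
\end{thm}

\begin{cor}\label{HK}
Fix a deformation type of compact hyperk\"ahler manifolds with $b_2\geq 18$, for example $\mathrm{K3}^{[m]}$ or $\mathrm{OG10}$. For primitive polarizations of sufficiently large degree, the \'etale fundamental group of each connected component of the moduli orbifold is the profinite completion of its monodromy group on $H^2$.
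\end{cor}

In the last section we return to \eqref{fundseq}. For $d\geq d_0$, two sections for $\mc F_{2d}$ give the same representation exactly when they differ by a character $G_K\to Z$, and the section conjecture for $\mc F_{2d}$ fails as soon as a section exists. We also show that every local system on $\mc F_{2d}(\CC)$ comes from a representation of $\Gamma_{2d}$.

The closest earlier result is Toledo's construction of projective varieties whose fundamental group is not residually finite \cite{Tol}. For a smooth totally geodesic divisor in certain compact quotients of a period domain, he bounds the order of a meridian in any finite quotient, using Raghunathan's extension of Deligne's theorem on central extensions \cite{Del}. Hu and Wu \cite{HW} have recently used this method in the sharp form that the square of the meridian dies. Because of the metaplectic group, central extensions cannot remove this factor of two, and a bound on the order of the meridians does not determine the profinite completion.

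Our argument kills the meridian itself and uses no central extensions. We find two copies of $\HH\times\HH$ in $D_\Delta$, each preserved by a Hilbert modular group, such that the two groups share a subgroup of finite index in $\SL_2(\ZZ)$. A copy of $\HH\times[-1,1]$ joins them, and meets the removed hyperplanes in a sparse family of geodesics in $\HH\times\{0\}$. By Serre's congruence subgroup theorem \cite{Ser}, a deep congruence subgroup of $\SL_2(\ZZ)$ preserves every sheet of a given finite cover at both ends. But every congruence subgroup has an element which moves a point across exactly one of the geodesics. This produces a rectangle whose boundary is a meridian and lifts to the cover. The picture is related to the bending construction of Johnson and Millson \cite{JM}, and it rests on the familiar fact that a thin group can be dense in the congruence topology. The idea of choosing a polarization so that a Shimura subvariety avoids the discriminant goes back to Borcherds, Katzarkov, Pantev and Shepherd-Barron \cite{BKPS}, and was carried out in all large degrees by Debarre and Macr\`i \cite{DM}.

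\subsection{Questions}
The value of $d_0$ given by the proof is very large, and finitely many degrees are left undecided. We know of no exception other than $d=1$. Carlson and Toledo \cite{CT} construct a local system on the space of smooth quartic surfaces which does not factor through the monodromy group, but quartics form only an open subset of $\mc F_4$. Does theorem \ref{main} hold for every $d\geq2$?

The hypothesis $b_2\geq 18$ provides room for a lattice embedding. It excludes the generalized Kummer and $\mathrm{OG6}$ types, and it would be interesting to know whether corollary \ref{HK} holds for them. Finally, for a full analogue of \cite[Thm 1.1]{PVZ} one has to determine which of the sections with a given representation, up to isomorphism, come from points over every completion of $K$. We do not address this here.

\subsection{Terminology}
We write $G_K$ for the absolute Galois group of $K$ and $\ol X$ for the base change to $\ol K\subset\CC$. The symbol $\ptop$ denotes the orbifold fundamental group. By the Riemann existence theorem, $\pi_1(\ol X)$ is the profinite completion of $\ptop(X(\CC))$. Base points are omitted. The upper half plane is $\HH$, and $\SL_2(\ZZ,\nu)$ is the principal congruence subgroup of level $\nu$. Hyperk\"ahler means irreducible holomorphic symplectic.

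\section{Quadratic forms and lattices}\label{lattices}

\subsection{Notation}
Lattices are non-degenerate and even, with quadratic form $q(u)=(u,u)/2$. The dual of $L$ is $L^\vee$, and direct sums of lattices are orthogonal. The hyperbolic plane $U$ has an isotropic basis $e,f$ with $(e,f)=1$. If $W$ is a non-degenerate subspace or sublattice, $u_W$ is the orthogonal projection of $u$ to its rational span. A vector $u$ is \emph{$B$-short} if $-B\leq q(u)<0$. We use two standard results.

\begin{itemize}
\item (Nikulin \cite[Thm 1.12.4]{Nik}.) Every even lattice of signature $(2,3)$ embeds primitively in $U^{\oplus2}\oplus E_8(-1)$.
\item (Eichler's criterion \cite[Prop.\ 3.3]{GHS}.) If $L$ contains $U^{\oplus 2}$, then two primitive vectors of $L^\vee$ with the same value of $q$ and the same class in $L^\vee/L$ lie in the same $\Or(L)$-orbit.
\end{itemize}

\subsection{A form in five variables}
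Let $V=\QQ^5$, with the form of signature $(2,3)$
\[ q_0(a,b,c,x,y)=4ac-b^2+4x^2-2y^2 \]
and the pairing $\langle u,v\rangle=q_0(u+v)-q_0(u)-q_0(v)$. Put
\[ T=\{x=y=0\},\qquad T_\pm=\{y=\pm x\},\qquad w_t=(0,0,0,1,t). \]
Then $T$ has signature $(1,2)$ and $T_\pm=T\oplus\QQ w_{\pm1}$ has signature $(2,2)$. For real $|t|\leq1$ the vector $w_t$ is positive and orthogonal to $T$. Finally put
\[ \eta_0=(0,1,0,0,1),\qquad \mc R=\{\eta\in\ZZ^5 : q_0(\eta)=-3,\ \eta\equiv\eta_0 \bmod 4\}. \]

\begin{lem}\label{five}
Let $\eta=(a,b,c,x,y)\in\mc R$.
\begin{enumerate}
\item The projections of $\eta$ to $T_+$ and to $T_-$ are positive vectors.
\item If $\eta$ is orthogonal to a positive vector of $T\otimes\RR$ and to $w_t$, where $|t|\leq 1$, then $t=0$, $(x,y)=(0,1)$ and $b^2-4ac=1$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $q_0=4ac-b^2+2(2x\mp y)^2-4(x\mp y)^2$, and $T_\pm$ is defined by $x\mp y=0$. So the value of $q_0$ on the projection is $-3+4(x\mp y)^2$. This is positive because $x\mp y$ is odd.

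In (2) the first condition gives $4ac-b^2\leq0$ and the second gives $x=ty/2$. Hence $-3=q_0(\eta)\leq (t^2-2)y^2\leq -y^2$. As $y\equiv1 \bmod 4$ we get $y=1$. Then $|x|\leq 1/2$, so $x=0$, $t=0$ and $b^2-4ac=1$.
\end{proof}

\begin{defn}\label{model}
Let $M$ be a lattice of signature $(2,*)$ and let $\delta\in M$ be $B$-short. A \emph{$B$-model} for $(M,\delta)$ is a linear embedding $V\subset M\otimes\QQ$, under which $q$ restricts to a positive multiple of $q_0$, such that
\begin{enumerate}[(a)]
\item $\delta_V$ is a nonzero multiple of $\eta_0$;
\item if $u\in M$ is $B$-short, not proportional to $\delta$, and $q(u_V)\leq0$, then $u_V$ is a nonzero multiple of an element of $\mc R\setminus\{\eta_0\}$.
\end{enumerate}
\end{defn}

\begin{lem}\label{six}
Let $1\leq m\leq B$ be integers. There is a lattice $L=\ZZ\delta\oplus L'$, with $q(\delta)=-m$ and $L'$ of signature $(2,3)$, such that $(L,\delta)$ has a $B$-model.
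\end{lem}
\begin{proof}
Put $R=3mB$ and $N=4R\cdot(2B)!$. Let $L$ be the free group of rank six with elements $u=k\delta+\xi$, where $k\in\ZZ$ and $\xi\in\ZZ^5$. Define
\begin{align}
q(u)&=-mk^2+R\big(k\langle\eta_0,\xi\rangle+Nq_0(\xi)\big)\label{q1}\\
&=\frac RN\,q_0(k\eta_0+N\xi)-\Big(m-\frac{3R}{N}\Big)k^2 .\label{q2}
\end{align}
By \eqref{q1}, $L$ is even. Since $m-3R/N\geq m/2$, formula \eqref{q2} shows that $L$ has signature $(2,4)$. The integer $\langle\eta_0,\xi\rangle$ is always even, so $(\delta,\xi)=R\langle\eta_0,\xi\rangle$ is divisible by $(\delta,\delta)=-2m$. Hence $\ZZ\delta$ is an orthogonal summand.

Embed $V$ as the subspace $k=0$, on which $q=RNq_0$. By \eqref{q2} we have $u_V=\xi+(k/N)\eta_0$, which gives (a). Suppose that $u$ is $B$-short and $q(u_V)\leq0$. Then \eqref{q2} gives $mk^2\leq 2B$. The integer $q(u)+mk^2$ lies between $-B$ and $2B$, and is divisible by $R$ by \eqref{q1}, so it is zero. Therefore $0<|k|\leq 2B$ and $k\langle\eta_0,\xi\rangle+Nq_0(\xi)=0$. Put $\eta=\eta_0+(N/k)\xi$. Then $\eta\equiv\eta_0\bmod4$ and
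\[ q_0(\eta)=-3+\frac{N}{k^2}\big(k\langle\eta_0,\xi\rangle+Nq_0(\xi)\big)=-3. \]
So $\eta\in\mc R$ and $u_V=(k/N)\eta$. If $\eta=\eta_0$ then $\xi=0$ and $u$ is proportional to $\delta$. This proves (b).
\end{proof}

\subsection{Lattices associated to a polarization}

\begin{prop}\label{exist}
Let $\Lambda$ be a lattice of signature $(3,n)$ with $n\geq15$, and let $B$ be a positive integer. There is a constant $d_0$ such that $(h^\perp,\delta)$ has a $B$-model whenever $h\in\Lambda$ is primitive, $q(h)\geq d_0$, and $\delta\in h^\perp$ is $B$-short.
\end{prop}
\begin{proof}
The group $\Or(\Lambda)$ has finitely many orbits on $B$-short vectors \cite[Thm 6.9]{BHC}. We may therefore fix $\delta$ and let $h$ vary in $\delta^\perp$. Put $m=-q(\delta)$.

\emph{Step 1: choices independent of $h$.} Let $I=U^{\oplus2}\oplus E_8(-1)$. The space $\delta^\perp\otimes\QQ$ has signature $(3,n-1)$ and dimension at least $17$, while $U\oplus I$ has signature $(3,11)$. In codimension at least three there is no $p$-adic obstruction to embedding one quadratic space in another. By the Hasse--Minkowski theorem, $\delta^\perp\otimes\QQ$ is therefore spanned by an even lattice
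\[ \Lambda_1=U\oplus I\oplus A \]
with $A$ negative definite. Put $\Lambda'=\ZZ\delta\oplus\Lambda_1$. Choose an integer $r>0$ with $r\Lambda\subset\Lambda'$ and $r\Lambda_1^\vee\subset\Lambda$, and put $B'=r^2B$.

Take $L=\ZZ\delta\oplus L'$ from lemma \ref{six}, applied to $m$ and $B'$, and embed $L'$ primitively in $I$. Then $L$ is primitive in $\Lambda'$. Let $J$ be the orthogonal complement of $L'$ in $I\oplus A$. It is negative definite of rank $j\geq7$ and has $A$ as an orthogonal summand. Let $S$ be the finite set of $B'$-short vectors in $J^\vee$. Choose an odd prime $p>2|S|+1$, not dividing $\det J$, such that $S\cap pJ^\vee=\emptyset$. Then $\ol J=J/pJ=J^\vee/pJ^\vee$ is a non-degenerate quadratic space over $\FF_p$.

We claim that for every $\epsilon\in\FF_p$ there is a vector $\ol v\in\ol J$ such that
\begin{equation}\label{generic}
\ol v\neq0,\qquad q(\ol v)=\epsilon,\qquad (\ol v,\lambda)\neq0\ \text{ for all }\lambda\in S.
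\end{equation}
Indeed, splitting off a hyperbolic plane shows that $q=\epsilon$ has at least $(p-1)p^{j-2}$ nonzero solutions. On a hyperplane of $\ol J$ the polynomial $q-\epsilon$ is nonzero of degree two, so it has at most $2p^{j-2}$ zeros there. The claim follows since $p-1>2|S|$.

\emph{Step 2: moving $h$.} Let $h\in\Lambda$ be primitive and orthogonal to $\delta$, with $q(h)>r^2p^2B'$. Let $h_1$ be the primitive vector of $\Lambda_1^\vee$ on the ray through $h$. As $rh_1$ is an integer multiple of $h$, we have $q(h_1)>p^2B'$. Let $\kappa\in A^\vee$ be the component of $h_1$ in $A\otimes\QQ$. Then $h_1\equiv\kappa \bmod\Lambda_1$, and $q(h_1)\in q(\kappa)+\ZZ$ is $p$-integral.

The coset $\kappa+J\subset J^\vee$ maps onto $\ol J$. Choose $v$ in it whose reduction satisfies \eqref{generic} with $\epsilon=q(h_1)\bmod p$. Since $q(v)\in q(\kappa)+\ZZ$, we have $q(h_1)-q(v)=pl$ for an integer $l$. The vector
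\[ h'=pe+lf+v\in\Lambda_1^\vee \]
satisfies $q(h')=q(h_1)$ and $h'\equiv h_1\bmod\Lambda_1$. It is primitive in $\Lambda_1^\vee$, because $(h',f)=p$ and $v\notin pJ^\vee$. By Eichler's criterion an isometry of $\Lambda_1$ takes $h_1$ to $h'$. Extend it to an isometry $g$ of $\Lambda'$ fixing $\delta$.

Let $M'$ be the orthogonal complement of $h'$ in $\Lambda'$. The map $u\mapsto r\,g(u)$ takes $B$-short vectors of $h^\perp\subset\Lambda$ to $B'$-short vectors of $M'$. So $g^{-1}$ carries any $B'$-model for $(M',\delta)$ to a $B$-model for $(h^\perp,\delta)$.

\emph{Step 3: the model.} We have $L\subset M'$, and we show that the $B'$-model $V$ for $(L,\delta)$ is also one for $(M',\delta)$. It is enough to prove that $q(u_V)>0$ for every $B'$-short $u\in M'\setminus L$. Write
\[ u=u_L+u',\qquad u'=se+tf+u_J,\qquad s,t\in\ZZ,\quad u_J\in J^\vee. \]
Then $(u',h')=0$, and $u'\neq0$ because $L$ is primitive. We claim that $q(u')<-B'$.

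Suppose $s\neq0$. The vector $u'-(s/p)h'$ lies in $\QQ f+J\otimes\QQ$, on which $q\leq0$. Hence
\[ q(u')=q\Big(u'-\frac sp h'\Big)-\frac{s^2}{p^2}\,q(h')<-B'. \]
Suppose $s=0$. Then $pt+(u_J,v)=0$. This shows that $u_J\neq0$, since otherwise $u'=0$, and that $u_J\notin S$, by \eqref{generic}. Hence $q(u')=q(u_J)<-B'$.

In both cases $q(u_L)=q(u)-q(u')>0$. The complement of $V$ in $L\otimes\QQ$ is negative definite, so $q(u_V)\geq q(u_L)>0$.
\end{proof}

\section{K3 surfaces}\label{K3}

\subsection{Period domains}
For a lattice or quadratic space $M$ of signature $(2,*)$, let $D(M)$ be the space of positive definite planes in $M\otimes\RR$. It is contractible. Orient these planes continuously, and let $\Or^+(M)$ be the group of isometries preserving the orientation. Sending a plane with oriented orthonormal basis $u_1,u_2$ to $[u_1+iu_2]$ identifies $D(M)$ with a component of
\[ \{[\omega]\in\mathbb P(M\otimes\CC) : (\omega,\omega)=0,\ (\omega,\ol\omega)>0\}. \]
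For a negative vector $u$, the planes orthogonal to $u$ form a smooth connected hypersurface $H_u$. If $\Delta$ is a set of $B$-short vectors in a lattice $M$, the family $(H_u)_{u\in\Delta}$ is locally finite, and we put
\[ D_\Delta=D(M)\setminus\bigcup_{u\in\Delta}H_u . \]
A \emph{meridian} of $H_u$ is the boundary of a small disc transverse to $H_u$ at a point lying on no other hypersurface of the family. Such points form a connected set, so the meridians of $H_u$ are freely homotopic up to orientation. As $D(M)$ is simply connected, the meridians normally generate the fundamental group of $D_\Delta$.

\subsection{Facts about K3 surfaces and hyperk\"ahler manifolds}
For a lattice of signature $(3,*)$, the group $\Or^+$ consists of the isometries preserving the orientation of positive three-planes. The global Torelli theorem and the surjectivity of the period map give the following.

\begin{thm}[{\cite[Ch.\ 6]{Huy}}]\label{torelli}
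There is an isomorphism of orbifolds $\mc F_{2d}(\CC)\cong[D_\Delta/\Gamma_{2d}]$, where $\Delta=\{u\in\Lambda_{2d}:q(u)=-1\}$. The group $\Gamma_{2d}$ has finite index in $\Or^+(\Lambda_{2d})$.
\end{thm}

In higher dimensions we form the moduli orbifold by disregarding automorphisms which act trivially on $H^2$. The roots are replaced by the MBM classes of Amerik and Verbitsky, whose orthogonal hyperplanes cut the positive cone into K\"ahler chambers.

\begin{thm}[{\cite{Ver,Mar,AV15,AV17}; see also \cite{Song}}]\label{hktorelli}
Let $X$ be a compact hyperk\"ahler manifold with $b_2\geq6$. Let $\Lambda$ be $H^2(X,\ZZ)$ with its Beauville--Bogomolov form, doubled if it is not even. Its signature is $(3,b_2-3)$.
\begin{enumerate}
\item The monodromy group $\mathrm{Mon}$ has finite index in $\Or(\Lambda)$.
\item The primitive MBM classes form a $\mathrm{Mon}$-stable set of $B$-short vectors, for some $B$.
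\item Each connected component of the moduli orbifold of primitively polarized manifolds deformation equivalent to $X$ has the form $[D_\Delta/\mathrm{Mon}_h]$. Here $h\in\Lambda$ corresponds to the polarization, and $\Delta$ is the set of primitive MBM classes in $h^\perp$.
\end{enumerate}
\end{thm}

The profinite completion of $\Gamma_{2d}$ is described by classical results.

\begin{lem}\label{completion}
For every $d\geq1$ we have $\widehat\Gamma_{2d}\cong(\mc K_{2d}/\{\pm1\})\rtimes\ZZ/2$, and the kernel of the map to $\Or(\Lambda_{2d}\otimes\hat\ZZ)$ is $Z$.
\end{lem}
\begin{proof}
The image of $\Spin(\LK)(\ZZ)$ in $\SO(\LK)$ is the kernel of the spinor norm with values in $H^1_{\mathrm{fppf}}(\ZZ,\mu_2)=\{\pm1\}$. This sign is detected over $\RR$, so the image is $\SO(\LK)\cap\Or^+(\LK)$. Let $\widetilde\Gamma$ be the stabilizer of $h$ in $\Spin(\LK)(\ZZ)$. The reflection in a root of $\Lambda_{2d}$ lies in $\Gamma_{2d}$ and has determinant $-1$. Hence $\Gamma_{2d}=(\widetilde\Gamma/\{\pm1\})\rtimes\ZZ/2$.

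The group $\widetilde\Gamma$ is the congruence subgroup of $\Spin(\Lambda_{2d}\otimes\QQ)$ defined by $\mc K_{2d}$. This quadratic space has dimension $21$ and Witt index two, so its spin group satisfies strong approximation and has trivial congruence kernel \cite{Kne,PR}. Thus the profinite completion of $\widetilde\Gamma$ is $\mc K_{2d}$. The last assertion holds because the kernel of $\Spin\to\SO$ over each $\QQ_p$ is $\{\pm1\}$.
\end{proof}

\section{Topological setup}\label{farey}

A \emph{wall} in $\HH$ is a geodesic
\[ \ell_\phi=\{z: a|z|^2+b\operatorname{Re}z+c=0\}, \]
where $\phi=aX^2+bXY+cY^2$ is an integral form with $b^2-4ac=1$ and $\phi\equiv XY\bmod4$. It joins the two zeros of $\phi$ in $\mathbb P^1(\QQ)$. A form of discriminant one is a product of two integral linear forms of determinant $\pm1$, so every wall is an edge of the Farey tessellation. Distinct forms give distinct, hence disjoint, walls, because $-\phi\not\equiv\phi\bmod 4$. The group $\SL_2(\ZZ,4)$ permutes the walls, and $\ell_{XY}$ is the imaginary axis.

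The points $1$, $3/2$, $2$ are the vertices of a Farey triangle. Let $\Theta$ be the group generated by their three stabilizers in $\SL_2(\ZZ,4)$.

\begin{lem}\label{dense}
For every $\nu\geq1$, the group $\Theta$ maps onto $\SL_2(\ZZ,4)/\SL_2(\ZZ,4\nu)$.
\end{lem}
\begin{proof}
After conjugating in $\SL_2(\ZZ)$ we may take the three points to be $\infty,0,1$. Then $\Theta$ is generated by the matrices $1+4E_i$, where
\[ E_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad E_2=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad E_3=\begin{pmatrix}1&-1\\1&-1\end{pmatrix}. \]
As $E_i^2=0$, the closure of $\Theta$ in $\SL_2(\hat\ZZ)$ contains $1+4\hat\ZZ E_i$. In particular it contains the subgroups $1+4\ZZ_pE_i$ of each factor $\SL_2(\ZZ_p)$. For odd $p$ these generate the whole factor. Modulo $2$ the $E_i$ are a basis of the matrices of trace zero, so the elements $1+2^jE_i$ generate $\SL_2(\ZZ,2^j)/\SL_2(\ZZ,2^{j+1})$ for every $j\geq2$. Hence the closure also contains the subgroup of level four in $\SL_2(\ZZ_2)$.
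\end{proof}

\begin{lem}\label{crossing}
Let $z_0=\frac12+i$. For every $\nu\geq1$ there are $\gamma\in\SL_2(\ZZ,\nu)$ and a path from $z_0$ to $\gamma z_0$ which meets the union of the walls exactly once, in a transverse crossing of $\ell_{XY}$.
\end{lem}
\begin{proof}
If $\phi\equiv XY\bmod 4$, the values $\phi(1,1)$, $\phi(3,2)$, $\phi(2,1)$ are congruent to $1,2,2$ modulo $4$. So no wall ends at $1$, $3/2$ or $2$. Let $C$ be the component of the complement of the walls containing the open triangle with these vertices. The Farey triangles at a given vertex are linked by edges ending at that vertex. Therefore $C$ contains every open Farey triangle with a vertex at $1$, $3/2$ or $2$. It follows that $\Theta$ preserves $C$, and that $C$ contains the triangle $(0,1,\infty)$, in which $z_0$ lies.

A wall ending at $\infty$ has $a=0$ and $b=1$, so its other end is in $4\ZZ$. Hence $C$ also contains the triangle $(3,4,\infty)$. Let $\tau\in\SL_2(\ZZ,4)$ be the translation $z\mapsto z-4$. Then $\tau C$ contains the triangle $(-1,0,\infty)$, and so contains $z_0-1$.

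By lemma \ref{dense} there is $\theta\in\Theta$ with $\gamma=\tau\theta\in\SL_2(\ZZ,4\nu)$. Both $z_0-1$ and $\gamma z_0$ lie in $\gamma C=\tau C$. Take the horizontal segment from $z_0$ to $z_0-1$, followed by a path to $\gamma z_0$ inside $\gamma C$.
\end{proof}

\section{Proof of main theorem}

A finite cover of $[D_\Delta/\Gamma]$ is a finite covering space $E\to D_\Delta$ together with a lift of the action of $\Gamma$. The following proposition is the central step.

\begin{prop}\label{meridian}
Let $M$ be a lattice of signature $(2,*)$, let $\Gamma\subset\Or^+(M)$ have finite index, and let $\Delta\subset M$ be a $\Gamma$-stable set of $B$-short vectors. Suppose that $\delta\in\Delta$ and that $(M,\delta)$ has a $B$-model. Then the meridians of $H_\delta$ have trivial monodromy in every finite $\Gamma$-equivariant covering space $E\to D_\Delta$.
\end{prop}
\begin{proof}
Let $V\subset M\otimes\QQ$ be the model, so that $D(T_\pm)\subset D(V)\subset D(M)$. Suppose that $u\in\Delta$ and that $H_u$ contains a plane $P\in D(V)$. Then $u_V$ is orthogonal to $P$, so $q(u_V)\leq0$. By definition \ref{model}, $u_V$ is a nonzero multiple of some $\eta\in\mc R$, and $\eta=\eta_0$ if and only if $H_u=H_\delta$. By lemma \ref{five}(1), $\eta$ is not orthogonal to a positive plane in $T_\pm\otimes\RR$. Therefore
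\[ D(T_+)\cup D(T_-)\subset D_\Delta . \]

\emph{Step 1: two Hilbert modular groups.} Let $F=\QQ(\sqrt2)$, with Galois conjugation $g\mapsto g'$. Identify $T_\pm$ with the space of matrices over $F$ satisfying ${}^tY'=Y$, by
\[ (a,b,c,x,\pm x)\mapsto Y=\begin{pmatrix}2a&b+x\sqrt2\\ b-x\sqrt2&2c\end{pmatrix}. \]
Then $q_0=4ac-b^2+2x^2=\det Y$. So $\SL_2(F)$ acts isometrically on $T_\pm$ by $Y\mapsto {}^t(g')^{-1}Yg^{-1}$. Extending by the identity on the orthogonal complement gives two homomorphisms
\[ \iota_\pm\colon\SL_2(F)\to\Or(M\otimes\QQ). \]
An element $g\in\SL_2(\QQ)$ fixes the antisymmetric matrix corresponding to $w_{\pm1}$. It acts on $T$, viewed as the space of forms $\phi=aX^2+bXY+cY^2$, by $\phi\mapsto\phi\circ g^{-1}$. Hence $\iota_+$ and $\iota_-$ agree on $\SL_2(\QQ)$, and this group acts trivially on $T^\perp$.

The group $\iota_\pm(\SL_2(\mc O_F))$ preserves a full lattice in $M\otimes\QQ$, so a subgroup of finite index in $\SL_2(\mc O_F)$ maps into $\Gamma$. Since $D(T_\pm)$ is contractible, the restriction of $E$ to it is a disjoint union of finitely many sheets, which this subgroup permutes. By Serre's theorem \cite{Ser}, every subgroup of finite index in $\SL_2(\mc O_F)$ contains a principal congruence subgroup. We conclude that there is an integer $\nu$ such that
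\begin{equation}\label{sheets}
\text{$\SL_2(\ZZ,\nu)$ maps into $\Gamma$ and preserves each sheet over $D(T_+)$ and over $D(T_-)$.}
\end{equation}

\emph{Step 2: joining the two surfaces.} For $z\in\HH$ let
\[ v_z=(1,\,-2\operatorname{Re}z,\,|z|^2,\,0,\,0)/\operatorname{Im}z\in T\otimes\RR . \]
Then $q_0(v_z)=4$ and $v_{\gamma z}=\gamma v_z$ for $\gamma\in\SL_2(\ZZ)$. Moreover
\begin{equation}\label{pairing}
\langle v_z,(a,b,c,x,y)\rangle=4\,(a|z|^2+b\operatorname{Re}z+c)/\operatorname{Im}z .
\end{equation}
Define
\[ \Phi\colon\HH\times[-1,1]\to D(V),\qquad \Phi(z,t)=\RR v_z+\RR w_t . \]
We have $\Phi(\gamma z,t)=\gamma\Phi(z,t)$ and $\Phi(z,\pm1)\in D(T_\pm)$.

Suppose $\Phi(z,t)\in H_u$ with $u\in\Delta$, and let $\eta\in\mc R$ be proportional to $u_V$. By lemma \ref{five}(2) and \eqref{pairing}, we have $t=0$ and $\eta=(a,b,c,0,1)$, and $z$ lies on the wall defined by $(a,b,c)$. If this wall is $\ell_{XY}$, then $\eta=\eta_0$ and $H_u=H_\delta$.

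The map $\Phi$ is transverse to $H_\delta$ along $\ell_{XY}\times\{0\}$. Indeed, $\Phi(z,t)=[\omega]$, where the real and imaginary parts of $\omega$ are the normalizations of $v_z$ and $\pm w_t$. Since $\langle v_z,\eta_0\rangle=4\operatorname{Re}z/\operatorname{Im}z$ and $\langle w_t,\eta_0\rangle=-4t$, the real and imaginary parts of $(\omega,\delta)$ are nowhere vanishing functions times $\operatorname{Re}z$ and $t$.

\emph{Step 3: the rectangle.} Take $\gamma\in\SL_2(\ZZ,\nu)$ and a path $\beta\colon[0,1]\to\HH$ from $z_0$ to $\gamma z_0$ as in lemma \ref{crossing}. Consider
\[ Q\colon[0,1]\times[-1,1]\to D(M),\qquad Q(s,t)=\Phi(\beta(s),t). \]
By step 2, exactly one point of the rectangle is mapped outside $D_\Delta$. It is an interior point, its image lies on $H_\delta$ and on no other hypersurface of the family, and the intersection is transverse. So the boundary of $Q$ is freely homotopic in $D_\Delta$ to a meridian of $H_\delta$.

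Let $y_-\in E$ be any point over $Q(0,-1)$. Lift the side $s=0$ starting at $y_-$, and call the end point $y_+$. The side $s=1$ is the translate of this side by $\gamma$, so it has a lift from $\gamma y_-$ to $\gamma y_+$. The side $t=\pm1$ lies in $D(T_\pm)$, so its lift starting at $y_\pm$ stays in one sheet. It ends at the point of that sheet over $\gamma Q(0,\pm1)$, and by \eqref{sheets} this point is $\gamma y_\pm$. The four lifts therefore form a closed loop. As $y_-$ was arbitrary, the boundary of $Q$ has trivial monodromy.
\end{proof}

\begin{proof}[Proof of theorem \ref{general}]
Take $d_0$ from proposition \ref{exist}, and let $E\to D_\Delta$ be a finite $\Gamma$-equivariant covering space. By proposition \ref{meridian} every meridian has trivial monodromy. The meridians normally generate the fundamental group of $D_\Delta$, so $E=D_\Delta\times\pi_0(E)$, with $\Gamma$ acting diagonally. Thus $\Sigma\mapsto D_\Delta\times\Sigma$ is an equivalence from finite $\Gamma$-sets to finite covers of $[D_\Delta/\Gamma]$. This is the assertion of the theorem.
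\end{proof}

\begin{proof}[Proof of theorem \ref{main} and corollary \ref{HK}]
Apply theorem \ref{general} with $\Lambda=\LK$ and $B=1$. Together with theorem \ref{torelli} it gives $\pi_1(\ol{\mc F_{2d}})\cong\widehat\Gamma_{2d}$, and lemma \ref{completion} describes this group and the kernel of $\alpha$. The constant is effective. Indeed, $\LK$ has one orbit of roots, we may take $\Lambda_1=\delta^\perp$ in proposition \ref{exist}, and the embedding of $L'$ and the prime $p$ can be found by a terminating search. Then $d_0=r^2p^2B'+1$.

Corollary \ref{HK} follows from theorems \ref{general} and \ref{hktorelli}.
\end{proof}

\section{Sections and local systems}

Let $K$ be a number field and let $d\geq d_0$. Write $\Pi=\pi_1(\mc F_{2d,K})$ and $\ol\Pi=\pi_1(\ol{\mc F_{2d}})$. The primitive part of the second cohomology of the universal K3 surface, with coefficients in $\hat\ZZ(1)$, gives a representation $\rho\colon\Pi\to\Or(\Lambda_{2d}\otimes\hat\ZZ)$ extending $\alpha$.

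\begin{lem}\label{central}
The subgroup $Z=\ker\alpha$ is central in $\Pi$.
\end{lem}
\begin{proof}
As $Z=\ol\Pi\cap\ker\rho$, it is normal. Write $\mc K_{2d}=\prod_p\mc K_p$, regard each $\mc K_p$ as a subgroup of $\ol\Pi$, and let $z_p$ be the element $-1\in\mc K_p$. The group $\mc K_pZ$ consists of the elements of $\ol\Pi$ which act trivially on $\Lambda_{2d}\otimes\ZZ_\ell$ for all $\ell\neq p$, so it is also normal in $\Pi$. The squares of its elements lie in $\mc K_p$. They include $z_p$, because the Clifford product of two orthogonal roots of $\Lambda_{2d}$ has square $-1$. Hence the set of those squares which lie in $Z$ is $\{1,z_p\}$, and this set is stable under conjugation. So each $z_p$ is central, and these elements generate $Z$ topologically.
\end{proof}

\begin{cor}\label{sections}
Let $s\colon G_K\to\Pi$ be a section of \eqref{fundseq}.
\begin{enumerate}
\item The sections $s'$ with $\rho\circ s'=\rho\circ s$ are exactly the twists $\chi s$ by continuous homomorphisms $\chi\colon G_K\to Z$.
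\item These twists form uncountably many $\ol\Pi$-conjugacy classes. In particular, not all of them come from $\mc F_{2d}(K)$.
\end{enumerate}
\end{cor}
\begin{proof}
We have $\rho\circ s'=\rho\circ s$ if and only if $\chi(\sigma)=s'(\sigma)s(\sigma)^{-1}$ lies in $Z$ for all $\sigma$. Since $Z$ is central, $\chi s$ is a homomorphism if and only if $\chi$ is. This proves (1).

Let $C$ be the closed subgroup of those $g\in\ol\Pi$ for which $gsg^{-1}=\chi_g s$ with $\chi_g\in\Hom(G_K,Z)$. Then $g\mapsto\chi_g$ is a homomorphism, and two twists of $s$ are conjugate exactly when their characters differ by some $\chi_g$. Identify $Z$ with $\prod_{p\neq2}\{\pm1\}$. The $p$-th coordinate of $\chi_g(\sigma)$ is a locally constant function on the profinite group $C\times G_K$. So the $p$-th coordinates of the $\chi_g$ form a finite subgroup $C_p$ of the infinite group $\Hom(G_K,\{\pm1\})$. The set of conjugacy classes of twists therefore maps onto the uncountable set
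\[ \prod_{p\neq2}\Hom(G_K,\{\pm1\})/C_p . \]
On the other hand there are only countably many polarized K3 surfaces over $K$.
\end{proof}

\begin{cor}\label{local}
Let $d\geq d_0$, let $\mc S$ be a connected finite cover of $\mc F_{2d}(\CC)$, and let $\Gamma\subset\Gamma_{2d}$ be the image of $\ptop(\mc S)$.
\begin{enumerate}
\item Every finite-dimensional representation of $\ptop(\mc S)$, over any field, factors through $\Gamma$.
\item Every smooth projective algebraic family of curves of genus at least two over $\mc S$ is isotrivial.
\end{enumerate}
\end{cor}
\begin{proof}
An isomorphism of profinite completions passes to corresponding subgroups of finite index. By theorem \ref{main}, every homomorphism from $\ptop(\mc S)$ to a residually finite group therefore factors through $\Gamma$. Finitely generated linear groups are residually finite by Malcev's theorem, which gives (1).

Mapping class groups are residually finite \cite{Gro}, so the monodromy of a family of curves also factors through $\Gamma$. A homomorphism from an irreducible lattice of real rank at least two to a mapping class group has finite image \cite{FM}. An algebraic family of curves with finite monodromy is isotrivial, by the theorem of the fixed part and Torelli's theorem.
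\end{proof}

\begin{exmpl}\label{sextics}
A K3 surface with an ample class of degree two is a double plane branched along a smooth sextic, and every smooth sextic occurs. The branch curves form a family of genus ten over $\mc F_2$ which is not isotrivial. By the proof of corollary \ref{local}, the map $\pi_1(\ol{\mc F_2})\to\widehat\Gamma_2$ is not injective.
\end{exmpl}

\end{document}
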